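\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,dsfont,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{as}{Assumption}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathds{1}}
\newcommand{\ud}{{\rm d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}
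\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Extremes of planar surfaces with stretched exponential gradients]{The extremal point process for planar random surfaces with stretched exponential and exponential gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study real-valued gradient surfaces on the $N\times N$ torus with potential $|t|^r$, $0<r\leq 1$, and smoothed versions of this potential. These are the Euclidean counterparts of branching random walks with stretched exponential and exponential displacements. We prove that the extremal point process converges, jointly with the field, and we identify the centring. In the non-convex case $r<1$ the limit is a Poisson process and the maximum has Gumbel fluctuations. For $r=1$, the continuous solid-on-solid model, the maximum minus $(1/2+2g)\log N$ converges in law, where $g\log N$ is the leading term of the variance. The limit is a Gumbel law shifted by the logarithm of a \emph{subcritical} multiplicative chaos. Thus this surface scales to the Gaussian free field while its extremes belong to another universality class. The proof rests on quantitative homogenization for an associated field of dependent, degenerate conductances.\smallskip

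\noindent\textbf{Keywords.} random surface, solid-on-solid model, point processes, stretched exponential distribution, Gaussian multiplicative chaos, homogenization

\noindent\textbf{AMS subject classification:} 60G70, 60K35, 82B41.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The extremes of a branching random walk (BRW) depend on the tail of its displacements. For thin tails the leading particles get ahead by many ordinary steps \cite{Aid,Mad}, and for regularly varying tails by a single big jump \cite{Dur,BHR}. In between, the two mechanisms act together. Dyszewski and Gantert \cite{DG}, following \cite{Gan,DGH}, obtained the extremal process for stretched exponential tails. Barral, Hu and Madaule \cite{BHM} and Chen and Hou \cite{CH} treated tails of exponential order for which one jump contributes a positive fraction of the maximum.\medskip

Much of the interest in BRW comes from its role as a hierarchical model of logarithmically correlated fields, and of planar random surfaces in particular. A random surface with potential $V$ on a finite graph is a field $\varphi$ with density proportional to
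\begin{equation}\label{eq:gibbs}
\exp\Big\{-\sum_{\{x,y\}\text{ edge}}V(\varphi_x-\varphi_y)\Big\}.
\end{equation}
On a tree this is exactly a BRW whose displacements have density proportional to $e^{-V}$. On a planar lattice of side $N$ the gradients are dependent, and the literature on the maximum $M_N$ concerns the analogue of the thin-tailed regime. There the centring is
\begin{equation}\label{eq:bramson}
\sqrt g\,\big(2\log N-\tfrac34\log\log N\big),
\end{equation}
where $g\log N$ is the leading term of the variance. For quadratic $V$ the centred maximum and the extremal process converge \cite{BDZ,BL}. For uniformly convex $V$ the first term is due to Belius and Wu \cite{BW}. Tightness around \eqref{eq:bramson} was proved by Schweiger, Wu and Zeitouni \cite{SWZ}, who state convergence in law as a conjecture.\medskip

In this article we determine the extremes of planar surfaces in the regime where big jumps and ordinary fluctuations both matter. Our main examples are $V(t)=|t|^r$ with $0<r\leq1$. We show that every extreme height is a spike of one site on top of an unusually high point of a Gaussian background. For $r<1$ the maximum is asymptotic to $(\frac12\log N)^{1/r}$, its fluctuations are of order $(\log N)^{1/r-1}$, and the extremal process is Poisson. The background affects the centring when $r\geq 2/3$, as it does on the tree. For $r=1$ we prove that
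\begin{equation}\label{eq:sos}
\P\big[M_N\leq(\tfrac12+2g)\log N+t\big]\to\E\big[\exp\{-C\,W e^{-4t}\}\big],
\end{equation}
where $W$ is the total mass of a subcritical Gaussian multiplicative chaos. Here $\frac12+2g>2\sqrt g$, so both terms of \eqref{eq:bramson} fail for the continuous solid-on-solid model.\medskip

We write the surface as a Gaussian free field in random conductances, as in \cite{BK,BSpo}. Brydges and Spencer \cite{BS} used this representation for sub-quadratic potentials and observed that the logarithms of the conductances have a log-concave law. Armstrong and Wu \cite{AW} proved the Gaussian scaling limit for $r=1$, and controlled large conductances by subcritical percolation. We use both ideas. Other scaling limits for non-convex potentials are in \cite{Ye,BCS}. Schweiger and Zeitouni \cite{SZ} showed that \eqref{eq:bramson} persists for Gaussian fields in a random environment whose defects are rare enough. In our case the defects create the maximum. We therefore need the random Green function up to an error $o(1)$, and a way of separating a spike from the background which loses only constant factors.\medskip

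Section~\ref{sec:prel} describes the model, and Section~\ref{sec:main} contains Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. In Section~\ref{sec:trim} we identify the configurations that produce high points. Section~\ref{sec:dec} decouples the local and macroscopic scales, and Section~\ref{sec:lim} completes the proof. The estimates on the Green function are proved in Section~\ref{sec:hom}.\medskip

Throughout, $N$ is large and $L=\log N$. The letters $c,C$ denote positive constants that do not depend on $N$ and may vary between formulas. For random $X$ and deterministic $y>0$ we write $X\prec y$ if $\|X\|_p\leq C_p\,y$ for every $p<\infty$, uniformly in $N$ and in the sites and scales involved. A maximum of $n$ variables that are $\prec1$ is $\prec n^\epsilon$ for every $\epsilon>0$.

\section{Preliminaries}\label{sec:prel}

Let $\T_N=(\Z/N\Z)^2$ with nearest neighbour edges. Let $\varphi$ have the density \eqref{eq:gibbs} on the space of functions $\T_N\to\R$ with sum zero, and put $M_N=\max_x\varphi_x$.

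\begin{as}\label{as:V}
We have $V(t)=(m^2+t^2)^{r/2}$, where either $0<r<1$ and $m\geq0$, or $r=1$ and $0\leq m<(\pi-3)/2$.
\end{as}

This assumption is in force from now on. A constant factor in front of $V$ only rescales $\varphi$ and $m$. We write $B_n(x)=x+[-n,n]^2$, $B_n=B_n(0)$ and $S_n=B_n\setminus B_{n-1}$. For a set of sites $A$, $\partial A$ is the set of edges with exactly one endpoint in $A$, and $e\subset A$ means that both endpoints of $e$ lie in $A$. The distance from $e$ to the origin is $|e|$, and $\be_1,\be_2$ are the unit vectors.\medskip

We next introduce the limiting objects. On $\T=(\R/\Z)^2$ let
\[
\Gc(z)=2\pi\sum_{k\in2\pi\Z^2\setminus\{0\}}|k|^{-2}e^{ik\cdot z},\qquad\text{so that}\qquad \Gc(z)=-\log|z|+c_0+O(|z|).
\]
The Gaussian free field $\Gamma$ is the centred Gaussian distribution with covariance $\Gc(z-z')$. Let $\Gamma_j(z)$ be its average over $z+[-e^{-j},e^{-j}]^2$. For $0\leq\gamma<2$ the Gaussian multiplicative chaos $W_\gamma$ is the random measure given, for continuous $f$, by the $L^1$ limit
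\begin{equation}\label{eq:gmc}
W_\gamma(f)=\lim_{j\to\infty}\int_\T f(z)\exp\big\{\gamma\Gamma_j(z)-\tfrac{\gamma^2}2\Var\Gamma_j(z)\big\}\,\ud z .
\end{equation}
Almost surely it is non-zero and has no atoms \cite{Ber,RV}. The measure $W_0$ is Lebesgue measure. We identify $\Gamma$ with its sequence of Fourier coefficients, in the product topology, and write $\widehat\varphi_N=(N^{-2}\sum_x\varphi_xe^{-ik\cdot x/N})_{k\in2\pi\Z^2}$. Point processes live on $\T\times(-\infty,\infty]$, with the vague topology.\medskip

Let $p$ be the law on $(0,\infty)$ with $\int e^{-t\kappa/2}p(\ud\kappa)=\exp\{-t^{r/2}\}$, a one-sided stable law. Then $e^{-V(t)}=\int e^{-\kappa(m^2+t^2)/2}p(\ud\kappa)$. Using this on every edge, we couple $\varphi$ with conductances $\kappa=(\kappa_e)$. Put $\rho_e=1/\kappa_e$ and
\[
\Lc u(x)=\sum_{y\sim x}\kappa_{xy}(u(x)-u(y)),\qquad \Ec(u,w)=\sum_e\kappa_e\nabla u(e)\nabla w(e),\qquad \Ec(u)=\Ec(u,u).
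\]
Given $\kappa$, the field $\varphi$ is centred Gaussian. Its covariance $G$ satisfies $\Lc G(x,\cdot)=\delta_x-N^{-2}$ and $\sum_yG(x,y)=0$. A subscript $\kappa$ indicates conditioning on $\kappa$. By the matrix-tree theorem, the law of $\kappa$ is proportional to
\begin{equation}\label{eq:kappa}
\Dc(\kappa)^{-1/2}\prod_ee^{-m^2\kappa_e/2}p(\ud\kappa_e),\qquad \Dc(\kappa)=\sum_{\text{spanning trees }\mathfrak t}\ \prod_{e\in\mathfrak t}\kappa_e .
\end{equation}
We write $R(x,y)=\Var_\kappa(\varphi_x-\varphi_y)$ for the effective resistance, and use the principles of Dirichlet, Thomson and Rayleigh as in \cite{LP}. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:convex}
There is a convex $C^1$ function $\psi\colon\R^3\to\R$ with $|\nabla\psi(\omega)|\leq C(1+|\omega|)$ such that $e^{\psi(\omega)}$ has law $p$ when $\omega$ is standard Gaussian. Moreover $\int\exp\{c\kappa^{-q}\}p(\ud\kappa)<\infty$ for some $c>0$, where $q=r/(2-r)$.
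\end{lemma}

We may thus write $\kappa_e=e^{\psi(\omega_e)}$, where $\omega=(\omega_e)$ has density proportional to
\begin{equation}\label{eq:omega}
\exp\Big\{-\tfrac12|\omega|^2-\tfrac12\log\Dc(\kappa)-\tfrac{m^2}2\sum_e\kappa_e\Big\}.
\end{equation}
The function $\log\Dc$ is convex and nondecreasing in $(\log\kappa_e)$, hence convex in $\omega$. So \eqref{eq:omega} is the standard Gaussian density times a log-concave function. Write $\partial_e=\partial/\partial\log\kappa_e$.

\begin{lemma}\label{lem:env}
{\rm(i)} For $s\geq2$ and every smooth integrable function $F$ of $\kappa$,
\begin{equation}\label{eq:poincare}
\|F-\E F\|_s^2\leq C_s\Big\|\sum_e(1+|\omega_e|^2)|\partial_eF|^2\Big\|_{s/2}.
\end{equation}
{\rm(ii)} We have $|\omega_e|\prec1$. The field $(\rho_e)$ is stochastically dominated by i.i.d.\ variables $\hat\rho_e$ with $\E\exp\{c\hat\rho_e^{\,q}\}\leq C$. For some constant $\kappa_*$, the set $\{e:\kappa_e>\kappa_*\}$ is dominated by Bernoulli percolation with parameter $1/100$.

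\noindent{\rm(iii)} If $r=1$, then $\E\rho_e<3/2+m$.
\end{lemma}

\begin{proof}
By Caffarelli's theorem \cite{Caf}, a law of the form \eqref{eq:omega} is the image of the standard Gaussian law under a $1$-Lipschitz map. So (i) follows from the Gaussian Poincar\'e inequality in $L^s$ and the chain rule.

Given the other coordinates, $\omega_e$ has a density proportional to $(1+\lambda\kappa_e)^{-1/2}e^{-m^2\kappa_e/2}$ with respect to the Gaussian law, for some $\lambda>0$. The normalising integral is at least $c(1+\lambda)^{-1/2}$, so this density is at most $C(1+\rho_e^{1/2})$. Revealing the edges one at a time gives (ii).

If $r=1$, then under $p$ the variable $\rho$ is the square of a standard Gaussian. Given $\varphi$, the density of $\rho_e$ is therefore proportional to $\rho^{-1/2}\exp\{-\rho/2-V(\nabla\varphi(e))^2/(2\rho)\}$, with mean $1+V(\nabla\varphi(e))$. Integration by parts gives $\sum_e\E[\nabla\varphi(e)V'(\nabla\varphi(e))]=N^2-1$. There are $2N^2$ edges, and $V(t)-tV'(t)\leq m$. This proves (iii).
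\end{proof}

\section{Main result}\label{sec:main}

The centring comes from the following balance. Raising the neighbourhood of a site to height $h$ has the Gaussian cost $h^2/(2gL)$. Raising the site itself from $h$ to $b$ stretches four edges and costs $4(b-h)^r$. For constants $g,\upsilon>0$ we put
\[
I_N(b)=\min_{0\leq h\leq b}\Big\{4(b-h)^r+\frac{h^2}{2gL}\Big\},\qquad d_N=(L/2)^{1/r},\qquad a_N=\frac{d_N^{1-r}}{4r}.
\]
The function $I_N$ increases continuously from $0$ to $\infty$. Let $b_N$ solve
\begin{equation}\label{eq:b}
I_N(b_N)=2L+\log(\upsilon a_N),
\end{equation}
and let $h_N$ be a minimiser in $I_N(b_N)$. The extremal process is
\[
\Lambda_N=\sum_{x\in\T_N}\delta_{(x/N,\ (\varphi_x-b_N)/a_N)} .
\]

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as:V} there is $g>0$ such that $\Var\varphi_0=g\log N+O(1)$. If $r=1$, then $g\leq(3+2m)/(4\pi)<1/4$. Put $\gamma=0$ if $r<1$ and $\gamma=4\sqrt g$ if $r=1$. There is $\upsilon\in(0,\infty)$ such that
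\[
(\widehat\varphi_N,\Lambda_N)\Rightarrow(\sqrt g\,\Gamma,\Lambda),
\]
where, given $\Gamma$, the process $\Lambda$ is Poisson with intensity $W_\gamma(\ud z)\otimes e^{-t}\ud t$.
\end{theorem}

\begin{corollary}\label{cor:main}
For every $\tau\in\R$,
\[
\P[M_N\leq b_N+a_N\tau]\to\E\big[\exp\{-W_\gamma(\T)e^{-\tau}\}\big].
\]
If $x^*$ is the position of the maximum, then $\max_{y\sim x^*}|\varphi_y-h_N|/\sqrt{\log N}$ is tight.
\end{corollary}

\begin{remark}
For $r=1$ we have $a_N=1/4$, $h_N=4g\log N$ and $b_N=(\frac12+2g)\log N+\frac14\log(\upsilon/4)$, which gives \eqref{eq:sos}. The highest site exceeds its neighbours by about $(\frac12-2g)\log N$. The inequality $g<1/4$, which for $m=0$ comes down to $3<\pi$, makes this spike positive and the chaos subcritical. It also gives $\frac12+2g>2\sqrt g$. This is a Euclidean version of the behaviour found for BRW in \cite{BHM}.
\end{remark}

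\begin{remark}
For $r<1$ the limit of the maximum is the standard Gumbel law. Expanding \eqref{eq:b} gives
\[
b_N=d_N+a_N\log(\upsilon a_N)+\frac{g\log N}{2a_N}+O\big(a_N^{-3}\log N\big)+o(a_N).
\]
The third term is $o(a_N)$ exactly when $r<2/3$. In the variational formula of \cite{DG} for BRW, more and more cumulants of the displacement appear as $r\uparrow1$, and the limiting process has clusters. In the plane $I_N$ involves only $g$, for every $r<1$, and there are no clusters.
\end{remark}

\begin{remark}
Our proof uses the translation invariance of the torus. We do not treat other boundary conditions, or the case $r=1$ with larger $m$.
\end{remark}

\section{Trimming lemmas}\label{sec:trim}

We will use the following description of the random covariance. It is proved in Section~\ref{sec:hom}.

\begin{theorem}\label{thm:green}
There are $\delta>0$ and $0<g\leq\limsup_N\E\rho_e/(2\pi)$ with the following properties.

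\noindent{\rm(i)} $G(x,x)-gL\prec1$, and $G(x,y)-g\,\Gc((x-y)/N)\prec|x-y|^{-\delta}$ for $x\neq y$.

\noindent{\rm(ii)} For a fixed box $B$ put $\Sigma_x=(G(x+z,x+z')-gL)_{z,z'\in B}$. Then $\Sigma_0$ converges in law to a random matrix $\Sigma$. For continuous $f$ and bounded continuous $F$,
\[
N^{-2}\sum_xf(x/N)F(\Sigma_x)\to\E F(\Sigma)\int_\T f(z)\,\ud z\qquad\text{in probability.}
\]
\end{theorem}

Together with Lemma~\ref{lem:env}(iii), this gives the assertions about $g$ in Theorem~\ref{thm:main}.

Let $\bar\varphi_x$ be the mean of the four neighbouring heights and let $\eta_x=(\varphi_y-\bar\varphi_x)_{y\sim x}$. If the height at $x$ is resampled given its neighbours, its law is
\[
\pi_x(\ud t)=Z(\eta_x)^{-1}\exp\Big\{-\sum_{y\sim x}V(t-\varphi_y)\Big\}\,\ud t ,
\]
where the normalisation $Z$ is continuous and positive. The aim of this section is to approximate $\lambda_x(\tau)=\pi_x((b_N+a_N\tau,\infty))$ in $L^1$.

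Let $X_n$ be the average of $\varphi$ over $S_n$. The uniform law on $S_j$ can be carried to that on $S_{j+1}$ by a flow bounded by $C/j$: move each vertex one step outwards and correct the discrepancy, of mass $1/(j+1)$, along the cycle $S_{j+1}$. Hence for $n\geq K\geq1$
\begin{equation}\label{eq:flow}
X_K-X_n=\sum_{e\subset B_n\setminus B_{K-1}}\vartheta_e\nabla\varphi(e),\qquad|\vartheta_e|\leq\frac C{K+|e|},
\end{equation}
for a deterministic flow $\vartheta$ and an absolute constant $C$. Up to a mass $O(1/N)$, the uniform law on $\T_N$ is a mixture of the uniform laws on the $S_j$. So a flow with the same bound carries the uniform law on $S_K$ to that on $\T_N$.

From now on $B=B_{2K}$ for a large constant $K$, and $\Hc=\sum_{e\subset B}|\nabla\varphi(e)|^r$. We repeatedly use $|s+t|^r\leq|s|^r+|t|^r$.

\begin{lemma}\label{lem:local}
For $0<\lambda<1$ we have $\sup_N\E e^{\lambda\Hc}<\infty$. If $K$ is large enough, then
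\[
Z(\eta_0)^{-1}\exp\Big\{\sum_{y\sim0}|\varphi_y-X_K|^r\Big\}\leq Ce^{2\Hc/3}.
\]
\end{lemma}

\begin{proof}
Since $0\leq V(t)-|t|^r\leq m^r$, we may replace $V$ by $|t|^r$ on the edges of $B$ at the cost of a constant factor. Then $\E e^{\lambda\Hc}$ is a ratio of two partition functions. In the representation \eqref{eq:kappa}, the numerator is obtained by multiplying the arguments $\kappa_e$, $e\subset B$, of $\Dc$ by $(1-\lambda)^{2/r}$. This changes $\Dc$ by a bounded factor, which proves the first claim.

Write $\Hc=\Hc_0+\Hc_1$, where $\Hc_0$ comes from the four edges at the origin. Some cycle $S_j$ with $K\leq j\leq2K$ contributes at most $\Hc_1/K$. By \eqref{eq:flow}, every $z\in S_j$ then satisfies
\[
|\varphi_z-X_K|^r\leq|\varphi_z-X_j|^r+|X_j-X_K|^r\leq\big(K^{-1}+(C/K)^r\big)\Hc_1\leq\Hc_1/24 .
\]
From each neighbour of the origin, three straight paths run to $S_j$ without visiting the origin. These twelve paths have no edge in common. Therefore
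\[
3\sum_{y\sim0}|\varphi_y-X_K|^r\leq\Hc_1+12\,\Hc_1/24 ,
\]
so the sum is at most $\Hc_1/2$. Integrating over $|t-t_0|\leq1$ gives $Z(\eta_0)\geq c\exp\{-\sum_{y\sim0}|t_0-\varphi_y|^r\}$ for every $t_0$. With $t_0=\varphi_0$ and $t_0=X_K$ we get
\[
Z(\eta_0)^{-1}\leq C\exp\{\min(\Hc_0,\Hc_1/2)\}\leq C\exp\{2\Hc_0/3+\Hc_1/6\}.
\]
The second claim follows.
\end{proof}

The next lemma extracts from the four neighbouring heights a common Gaussian part of variance at most $gL$. The remainder is too light to compete with a spike.

\begin{lemma}\label{lem:split}
If $K$ is large enough, then on an extension of the probability space there is a variable $H$ with the following properties. Given $\kappa$, it is centred Gaussian with variance $v\leq gL$ and independent of $(\varphi_y-H)_{y\sim0}$. Moreover
\[
U=Z(\eta_0)^{-1}\exp\Big\{\sum_{y\sim0}|\varphi_y-H|^r\Big\}\qquad\text{satisfies}\qquad\sup_N\E U^{5/4}<\infty .
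\]
\end{lemma}

\begin{proof}
Let $H_0$ be $X_K$ minus its conditional expectation given $\kappa$ and the gradients in $B$. Put $v_0=\Var_\kappa H_0$ and $v=\min(v_0,gL)$. Using an extra Gaussian variable, split $H_0$ into two independent centred Gaussians, and let $H$ be the one with variance $v$. Since $\varphi_y-H_0$ is a function of $\kappa$ and the gradients in $B$, the independence holds, and $\Var_\kappa(X_K-H)=\Var_\kappa X_K-v$. By Lemma~\ref{lem:local}, $U\leq C\exp\{2\Hc/3+4|X_K-H|^r\}$. By H\"older's inequality with exponents $10/9$ and $10$, it suffices to show that
\begin{equation}\label{eq:fifty}
\sup_N\E\exp\{50|X_K-H|^r\}<\infty .
\end{equation}

We have $v_0=\sup\{2w(0)-\Ec(w)\}$ over all $w$ that have sum zero and are constant on $B$. Let $G_*=\min_BG(0,\cdot)$ and let $w$ be $\min(G(0,\cdot),G_*)$ minus its mean. This mean is at most $0$, and $\Ec(w)\leq\Ec(G(0,\cdot),w)=w(0)$. Thus $v_0\geq G_*$.

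Call an integer $n\in[2K,N/10]$ \emph{nice} if $|G(y,y')-g\log(N/n)|\leq C_1$ for all $y,y'\in B_{4n}$ with $|y-y'|\geq n/2$. Let $\nu$ be the smallest nice integer, with $\nu=N$ if there is none. For a suitable $C_1$, Theorem~\ref{thm:green}(i) and a union bound give $\nu\prec1$.

Let $n$ be nice and $z\in B_n$. The function $G(z,\cdot)-G(4n\be_1,\cdot)$ is superharmonic on $B_{2n}$ and at least $-2C_1$ on $S_{2n}$. Hence $G(z,z')\geq g\log(N/n)-3C_1$ for all $z,z'\in B_n$. The same lower bound follows for $v_0$ and for $\Var_\kappa X_n$. Now
\[
\Var_\kappa X_K=\Var_\kappa(X_K-X_n)+2\Cov_\kappa(X_K,X_n)-\Var_\kappa X_n ,
\]
and the first term is bounded by Thomson's principle and \eqref{eq:flow}. We obtain
\begin{equation}\label{eq:rem}
\Var_\kappa(X_K-H)\leq C+g\log\nu+CT_\nu,\qquad T_n=\sum_{e\subset B_n}w_e\rho_e,\quad w_e=(K+|e|)^{-2},
\end{equation}
with $C$ independent of $K$. If no integer is nice, \eqref{eq:rem} follows directly from the flow to the uniform law on $\T_N$.

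Young's inequality gives $50|\sigma z|^r\leq z^2/4+C\sigma^{2q}$. Integrating over a standard Gaussian $z$, we bound the expectation in \eqref{eq:fifty} by $C\E[\nu^C\exp\{C_2T_\nu^q\}]$, where $C_2$ does not depend on $K$. As $q\leq1$, we have $T_n^q\leq1+\sum_{e\subset B_n}\min\{w_e\rho_e,(w_e\rho_e)^q\}$. For large $K$, Lemma~\ref{lem:env}(ii) therefore gives
\[
\E e^{2C_2T_n^q}\leq C\prod_{e\subset B_n}\Big(1+2C_2w_e\,\E\big[\hat\rho_e\exp\{2C_2K^{-2q}\hat\rho_e^{\,q}\}\big]\Big)\leq Cn^C .
\]
By the Cauchy--Schwarz inequality, the expectation in \eqref{eq:fifty} is at most $C\sum_nn^C\,\P[\nu=n]^{1/2}$. This is bounded because $\nu\prec1$.
\end{proof}

Fix such a $K$. Put $D_N=b_N-h_N$ and $s_N=h_N/(gL)$. If $r=1$, then $s_N=4$ and $D_N\sim(\frac12-2g)L$, because $g<1/4$. If $r<1$, then \eqref{eq:b} gives $h_N=O(L)$ and $b_N\geq(1+o(1))d_N$. So the minimiser is interior and $s_N=4rD_N^{r-1}\to0$. It follows that $h_N^2/L=o(L)$ and $D_N\sim d_N$. In both cases
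\begin{equation}\label{eq:s}
s_Na_N\to1,\qquad s_N\to s_\infty:=\gamma/\sqrt g,\qquad \upsilon N^2a_N\,e^{-4D_N^r-s_Nh_N}=e^{-s_N^2gL/2}.
\end{equation}
Let $\chi_A(\cdot)=\min\{1,(2-|\cdot|/A)_+\}$ and define
\[
Y_x^A=\frac{\chi_A(\Sigma_x)\chi_A(\eta_x)}{Z(\eta_x)}\exp\big\{s_N\bar\varphi_x-s_N^2gL/2\big\}.
\]

\begin{proposition}\label{prop:trim}
For every $\upsilon>0$ and $\tau\in\R$ we have $\sup_NN^2\E\lambda_0(\tau)<\infty$ and
\[
\lim_{A\to\infty}\limsup_{N\to\infty}\E\big|\upsilon N^2\lambda_0(\tau)-e^{-\tau}Y_0^A\big|=0 .
\]
\end{proposition}

\begin{proof}
We drop the subscript $N$. Let $Q(u)=\int_{b+a\tau}^\infty e^{-4|t-u|^r}\ud t$. We claim that for some $\epsilon_N\to0$ and all $u\in\R$,
\begin{equation}\label{eq:Q}
N^2Q(u)\leq C\exp\big\{su-s^2gL/2+\epsilon_N(u-h)^2/L\big\}.
\end{equation}
For $r=1$ this follows from $|t-u|\geq t-u$ and \eqref{eq:s}. For $r<1$ put $w=h-u+a\tau$ and $z=(D+w)_+$. Then $Q(u)\leq C(1+z)^{1-r}e^{-4z^r}$ and $(1+z)^{1-r}\leq Cae^{w^2/D^2}$. Also
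\[
4z^r\geq4D^r+sw-CD^{r-2}w^2 .
\]
This is Taylor's formula if $|w|\leq D/2$, and otherwise the right side is negative for large $C$. Since $LD^{r-2}\to0$ and $a^2D^{r-2}\to0$, the claim follows from \eqref{eq:s}.

Under the tilt $e^{sH}$ the variable $H-h$ has mean $-s(gL-v)$. So \eqref{eq:Q} gives
\[
N^2\E_\kappa Q(H)\leq C\exp\big\{-s^2(gL-v)/2+2\epsilon_Ns^2(gL-v)^2/L\big\}\leq C .
\]
Since $V(t-\varphi_y)\geq|t-H|^r-|\varphi_y-H|^r$, we have $\lambda_0(\tau)\leq Q(H)U$. Lemma~\ref{lem:split} now gives the first assertion. For $\chi=\chi_A(\Sigma_0)\chi_A(\eta_0)$ it also gives
\[
N^2\E[\lambda_0(\tau)(1-\chi)]\leq C\E[U(1-\chi)]\leq C\,\P[\chi\neq1]^{1/5}.
\]
The right side tends to $0$ as $A\to\infty$, uniformly in $N$.

Now fix $A$ and $k$. On $\{\chi\neq0,\ |\bar\varphi_0-h|\leq k\sqrt L\}$ we have $\sum_{y\sim0}V(t-\varphi_y)=4(t-\bar\varphi_0)^r+o(1)$ uniformly in $t\geq b+a\tau$. Using $\int_z^\infty e^{-4t^r}\ud t\sim z^{1-r}e^{-4z^r}/(4r)$, Taylor's formula and \eqref{eq:s}, we find that uniformly on this event
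\[
\upsilon N^2\lambda_0(\tau)\chi=(1+o(1))\,e^{-\tau}Y_0^A .
\]
Finally, $N^2\lambda_0(\tau)\chi$ and $Y_0^A$ are both at most $C_A\1_{\{|\Sigma_0|\leq2A\}}$ times the right side of \eqref{eq:Q} at $u=\bar\varphi_0$. If $|\Sigma_0|\leq2A$, then $\Var_\kappa\bar\varphi_0=gL+O(A)$, and under the tilt $e^{s\bar\varphi_0}$ the mean of $\bar\varphi_0$ is $h+O(A)$. Hence $\E Y_0^A\leq C_A$, and the event $\{|\bar\varphi_0-h|>k\sqrt L\}$ contributes at most $C_Ae^{-ck^2}$ to both expectations. Let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Decoupling}\label{sec:dec}

We now show that the local factors in $Y_x^A$ average out, while the exponential factor produces the chaos. For $r=1$ the parameter $\gamma$ need not lie in the $L^2$ phase. We adapt the truncated second moment argument of Berestycki \cite{Ber}, applied conditionally on $\kappa$.

\begin{proposition}\label{prop:dec}
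For every $A$ there is $\upsilon_A\geq0$, not depending on $\upsilon$, such that $\E Y_0^A\to\upsilon_A$ and, for continuous $f\colon\T\to\R$,
\[
\Big(\widehat\varphi_N,\ N^{-2}\sum_xf(x/N)Y_x^A\Big)\Rightarrow\big(\sqrt g\,\Gamma,\ \upsilon_AW_\gamma(f)\big).
\]
The constant $\upsilon_A$ is nondecreasing in $A$ and positive for large $A$.
\end{proposition}

\begin{proof}
Write $s=s_N$. Constants may depend on $A$. By the Cameron--Martin formula,
\[
\E_\kappa Y_x^A=\chi_A(\Sigma_x)\,e^{s^2(\Var_\kappa\bar\varphi_x-gL)/2}\,\E_\kappa\big[(\chi_A/Z)\big(\eta_x+s\Cov_\kappa(\eta_x,\bar\varphi_x)\big)\big].
\]
The right side equals $F_s(\Sigma_x)$, where $F_s(\Sigma)$ is jointly continuous, has compact support in $\Sigma$ and does not otherwise depend on $N$. Put $\upsilon_A=\E F_{s_\infty}(\Sigma)$. It remains to prove the convergence in law.

\emph{Truncation.} For integers $1\leq j\leq L$ let $\varphi_{x,j}$ be the average of $\varphi$ over $B_{Ne^{-j}}(x)$, and put $\varphi_{x,\infty}=\bar\varphi_x$. Let $\ell(x,y)=\log(N/(1+|x-y|))$. Theorem~\ref{thm:green}(i) shows that
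\[
\Theta(z):=\max_y|G(z,y)-g\ell(z,y)|\prec1 .
\]
Call $x$ \emph{good} if the average of $\Theta$ over every box centred at $x$ is at most $A'$. By the Hardy--Littlewood maximal inequality and translation invariance, this fails with probability at most $C/A'$. For good $x$ and all $y,i,j$,
\begin{equation}\label{eq:cov}
\Cov_\kappa(\varphi_{x,i},\varphi_{y,j})=g\min\{i,j,\ell(x,y)\}+O(1+A').
\end{equation}
Put $Y_{x,\infty}=Y_x^A$ and, for an integer $J$,
\[
Y_{x,J}=F_s(\Sigma_x)\exp\big\{s\varphi_{x,J}-\tfrac{s^2}2\Var_\kappa\varphi_{x,J}\big\}.
\]
For both $i=J$ and $i=\infty$ we have $Y_{x,i}\leq C\exp\{s\varphi_{x,i}-\frac{s^2}2\Var_\kappa\varphi_{x,i}\}$. Since $gs_\infty^2<4$, we can fix $\theta>s_\infty$ with
\begin{equation}\label{eq:theta}
gs_\infty^2-\tfrac g2(2s_\infty-\theta)_+^2<2 .
\end{equation}
Let $\Ac_{x,i}$ be the event that $x$ is good and $\varphi_{x,j}\leq\theta gj$ for all $j_0\leq j\leq\min(i,L)$. Under the tilt $e^{s\varphi_{x,i}}$, the variable $\varphi_{x,j}$ has mean $sgj+O(1)$ and variance $gj+O(1)$. Hence
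\begin{equation}\label{eq:first}
\E[Y_{x,i};\Ac_{x,i}^c]\leq C/A'+C_{A'}e^{-cj_0}.
\end{equation}
Put $\Delta_x=Y_{x,\infty}\1_{\Ac_{x,\infty}}-Y_{x,J}\1_{\Ac_{x,J}}$. We claim that, for fixed $A'$ and $j_0$,
\begin{equation}\label{eq:second}
\lim_{J\to\infty}\limsup_{N\to\infty}N^{-4}\sum_{x,y}|\E[\Delta_x\Delta_y]|=0 .
\end{equation}
The quantity $\E_\kappa[\Delta_x\Delta_y]$ is the alternating sum of the four terms
\[
E_{i,i'}=\E_\kappa[Y_{x,i}Y_{y,i'};\Ac_{x,i}\cap\Ac_{y,i'}],\qquad i,i'\in\{J,\infty\}.
\]

\emph{Close pairs.} Let $j_1,J\geq j_0$ and $\ell(x,y)\geq j_1$. Put $j=\lfloor\min\{i,i',\ell(x,y)\}\rfloor$. Under the tilt $e^{s(\varphi_{x,i}+\varphi_{y,i'})}$ the mean of $\varphi_{x,j}$ is $2sgj+O(1)$, while $\varphi_{x,j}\leq\theta gj$ on $\Ac_{x,i}$. By \eqref{eq:cov} and \eqref{eq:theta},
\[
E_{i,i'}\leq C\exp\big\{gs^2j-\tfrac g2(2s-\theta)_+^2j\big\}\leq Ce^{(2-c)\ell(x,y)} .
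\]
These pairs contribute at most $Ce^{-cj_1}$ to \eqref{eq:second}.

\emph{Distant pairs.} Let $\ell(x,y)<j_1$. Then $E_{i,i'}\leq C_{j_1}$, and the tilted means of $\varphi_{x,j}$ and $\varphi_{y,j}$ are at most $sgj+C_{j_1}$. Dropping the constraints with $j>j_2$ therefore changes $E_{i,i'}$ by at most $C_{j_1}e^{-cj_2}$. We drop them, take $J>j_2$, and let $x/N\to z$ and $y/N\to z'\neq z$.

Consider the box averages of level at most $J$ at $x$ and $y$. By Theorem~\ref{thm:green}(i), their conditional covariances with each other and with $\bar\varphi_x,\bar\varphi_y$ converge in probability to those of $\sqrt g\,\Gamma$. The same holds for $\Cov_\kappa(\bar\varphi_x,\bar\varphi_y)$. The conditional covariances of $\eta_x$ with these box averages, with $\bar\varphi_y$ and with $\eta_y$ tend to $0$, and likewise with $x$ and $y$ exchanged. As $\chi_A/Z$ is continuous with compact support, the Cameron--Martin formula gives
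\[
E_{i,i'}-\1_{\{x,y\text{ good}\}}F_s(\Sigma_x)F_s(\Sigma_y)\,e^{\gamma^2\Cov(\Gamma_i(z),\Gamma_{i'}(z'))}P_{i,i'}\to0\quad\text{in probability.}
\]
Here covariances involving $\Gamma_\infty=\Gamma$ are defined through $\Gc$, and $P_{i,i'}$ is the probability that
\[
\Gamma_j(w)+\gamma\Cov\big(\Gamma_j(w),\Gamma_i(z)+\Gamma_{i'}(z')\big)\leq\theta\sqrt g\,j\qquad\text{for }w\in\{z,z'\},\ j_0\leq j\leq j_2 .
\]
As $J\to\infty$, the product of the last two factors has the same limit for all four pairs $(i,i')$. By bounded convergence, the upper limit in \eqref{eq:second} is at most $Ce^{-cj_1}+C_{j_1}e^{-cj_2}$. Letting $j_2\to\infty$ and then $j_1\to\infty$ proves \eqref{eq:second}.

\emph{Conclusion.} By \eqref{eq:first} and \eqref{eq:second},
\[
\lim_{J\to\infty}\limsup_{N\to\infty}\E\Big|N^{-2}\sum_xf(x/N)(Y_x^A-Y_{x,J})\Big|=0 .
\]
Fix $J$. By Theorem~\ref{thm:green}(i), the conditional covariances of $(\varphi_{x,J})_x$ and of finitely many Fourier coefficients converge to those of $\sqrt g\,\Gamma$, uniformly in $x$, in probability. The limits are continuous. So we may replace $\varphi_{x,J}$ by a function that is constant on squares of side $\epsilon N$, with an error that vanishes in probability as $N\to\infty$ and $\epsilon\to0$. Applying Theorem~\ref{thm:green}(ii) on each square, we see that jointly with $\widehat\varphi_N$,
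\[
N^{-2}\sum_xf(x/N)Y_{x,J}\Rightarrow\upsilon_A\int_\T f(z)\exp\big\{\gamma\Gamma_J(z)-\tfrac{\gamma^2}2\Var\Gamma_J(z)\big\}\,\ud z .
\]
The proposition follows from \eqref{eq:gmc}.
\end{proof}

\section{Convergence of the point processes}\label{sec:lim}

The last step identifies the limit through Mecke's equation for Poisson processes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:trim}, the constants $\upsilon_A$ are bounded. We take $\upsilon=\lim_A\upsilon_A\in(0,\infty)$. Let $\tilde\pi_x$ be the image of $\pi_x$ under $t\mapsto(x/N,(t-b_N)/a_N)$. Put $\Pi_N=\sum_x\tilde\pi_x$, $\Pi=W_\gamma\otimes e^{-t}\ud t$ and $\Kc_\tau=\T\times(\tau,\infty]$. Propositions~\ref{prop:trim} and~\ref{prop:dec} give
\begin{equation}\label{eq:Pi}
(\widehat\varphi_N,\Pi_N(f))\Rightarrow(\sqrt g\,\Gamma,\Pi(f)),\qquad\E\Pi_N(\Kc_\tau)\to e^{-\tau}=\E\Pi(\Kc_\tau).
\end{equation}
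This holds first for linear combinations $f$ of functions $f_0(z)\1_{\{t>\tau\}}$ with $f_0$ continuous. By uniform approximation it holds for all continuous $f$ with compact support. In particular $\Pi_N(\Kc_\tau)$ is uniformly integrable. Since $W_\gamma$ has no atoms, we also get $\max_x\lambda_x(\tau)\to0$ in probability.

Given $\varphi$, draw $t$ from $\pi_x$, replace $\varphi_x$ by $t$, and subtract $(t-\varphi_x)/N^2$ from all heights. The new field has the law of $\varphi$. Since $\varphi_x\prec L$, the subtracted constant exceeds $1/N$ in absolute value with probability $o(N^{-2})$. It follows that $\E\Lambda_N(\Kc_\tau)\to e^{-\tau}$. So $(\widehat\varphi_N,\Lambda_N)$ is tight. Let $(\sqrt g\,\Gamma,\Lambda)$ be a subsequential limit.

Let $f\geq0$ be continuous with support in $\Kc_{\tau+1}$, let $u>0$, and put $f_u=fe^{-uf}$. Let $\Phi$ be a bounded Lipschitz function of finitely many Fourier coefficients. Write $\Lambda_N^x$ for $\Lambda_N$ without the point coming from $x$. Resampling at each $x$ gives
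\[
\E\big[\Lambda_N(f)e^{-u\Lambda_N(f)}\Phi(\widehat\varphi_N)\big]=\sum_x\E\big[\tilde\pi_x(f_u)e^{-u\Lambda_N^x(f)}\Phi(\widehat\varphi_N)\big]+o(1).
\]
Indeed, by uniform continuity of $f$ and $\Phi$, the error is at most
\[
C\E\big[\Pi_N(\Kc_\tau)\min\{1,\epsilon_N(1+\Lambda_N(\Kc_\tau))\}\big]+o(1)
\]
for some $\epsilon_N\to0$. Replacing $\Lambda_N^x$ by $\Lambda_N$ costs at most
\[
C\E\min\big\{\Pi_N(\Kc_\tau),\ \Lambda_N(\Kc_\tau)\max_x\lambda_x(\tau)\big\}.
\]
Both errors tend to $0$ by uniform integrability. Since $\Pi$ is a function of $\Gamma$, the convergence \eqref{eq:Pi} holds jointly with $\Lambda_N$ along our subsequence. Therefore
\[
\E\big[\Lambda(f)e^{-u\Lambda(f)}\,\big|\,\Gamma\big]=\Pi(f_u)\,\E\big[e^{-u\Lambda(f)}\,\big|\,\Gamma\big],\qquad u>0 .
\]
This is a linear differential equation in $u$. Its solution gives $\E[e^{-\Lambda(f)}\,|\,\Gamma]=\exp\{-\Pi(1-e^{-f})\}$, which identifies the limit.
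\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first claim is the convergence of $\P[\Lambda_N(\Kc_\tau)=0]$. For the second, consider the sites $x$ with $\varphi_x>b_N+a_N\tau$ that have a neighbour $y$ with $|\varphi_y-h_N|>2k\sqrt L$. By resampling and Proposition~\ref{prop:trim}, their expected number is at most $C\E[Y_0^A;|\bar\varphi_0-h_N|>k\sqrt L]$, up to an error that vanishes as $N\to\infty$ and then $A\to\infty$. The proof of that proposition bounds this expectation by $C_Ae^{-ck^2}$. Together with the first claim this gives tightness.
\end{proof}

\section{Homogenization of the Green function}\label{sec:hom}

In this section we prove Theorem~\ref{thm:green}. We bound fluctuations by combining a Poincar\'e inequality with elliptic regularity, in the tradition of Naddaf and Spencer and of Gloria and Otto \cite{GO}. The regularity comes from Widman's hole-filling argument, and the mean is identified by a div-curl computation. The exponent $\delta\in(0,1)$ may decrease from one statement to the next.

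Let $\Cc_x$ be the set of sites joined to $x$ by edges with $\kappa_e>\kappa_*$. By Lemma~\ref{lem:env}(ii), $|\Cc_x|$ has exponential tails. The first lemma replaces an upper bound on the conductances.

\begin{lemma}\label{lem:flux}
If $e$ has an endpoint in $\Cc=\Cc_x$, then every complex function $u$ satisfies
\[
\kappa_e|\nabla u(e)|\leq\sum_{e'\in\partial\Cc}\kappa_{e'}|\nabla u(e')|+\sum_{z\in\Cc}|\Lc u(z)| .
\]
\end{lemma}

\begin{proof}
After a rotation we may pass to the real part of $u$. We may also assume that $e=\{y,y'\}\subset\Cc$ with $u(y)>u(y')$. The sum of $\Lc u$ over $\{z\in\Cc:u(z)\geq u(y)\}$ is the total current leaving this set. The edges inside $\Cc$ that leave the set, $e$ among them, carry nonnegative current.
\end{proof}

Call an integer $n\in[2,N/20]$ \emph{regular} if
\[
\max_{z\in B_{4n}}|\Cc_z|\leq n/2\qquad\text{and}\qquad\sum_{z\in B_{4n}}\Big(|\Cc_z|^3+\sum_{e\ni z}\rho_e\Big)\leq C_0n^2 .
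\]
Let $n_*\geq2$ be minimal such that all $n\in[n_*,N/20]$ are regular. By Lemma~\ref{lem:regular} in the appendix, $n_*\prec1$ for a suitable $C_0$.

\begin{lemma}\label{lem:dipole}
Let $\ell,n\geq1$, $x'\in B_\ell(x)$ and $u=G(x,\cdot)-G(x',\cdot)$. Then $R(x,x')\prec\log(2\ell)$ and
\[
\osc_{\T_N\setminus B_n(x)}u\prec\log(2\ell)\Big(\frac\ell n\Big)^\delta,\qquad u(y)\prec\log(2\ell)\Big(\frac\ell{1+|x-y|}\Big)^\delta .
\]
If $e=\{x,x'\}$ is an edge, both displayed bounds also hold for $\kappa_eu$, with $\ell=1$.
\end{lemma}

\begin{proof}
Take $x=0$. The bound on $R=R(0,x')$ follows from Thomson's principle, applied to the current flow for unit conductances, and Minkowski's inequality. Recall that $\Ec(u)=\osc_{\T_N}u=R$.

Let $\Ec_n$ be the energy of $u$ on the edges not contained in $B_n$. For regular $n\geq\ell$ and $2n<j\leq4n$ put
\[
O_j=\sum_{e\subset S_j}|\nabla u(e)|+\sum_{e\in\partial B_{j-1}}\kappa_e|\nabla u(e)| .
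\]
A cluster $\Cc$ that meets $B_{4n}\setminus B_{2n}$ avoids $B_n$, and its boundary edges are counted in $\Ec_n-\Ec_{5n}$. By Lemma~\ref{lem:flux}, the edges touching $\Cc$ carry a total absolute current of at most $C|\Cc|^{3/2}$ times the square root of the energy on $\partial\Cc$. The Cauchy--Schwarz inequality and regularity now give
\[
\sum_{2n<j\leq4n}O_j\leq Cn(\Ec_n-\Ec_{5n})^{1/2}.
\]
Choose $j$ with $O_j^2\leq C(\Ec_n-\Ec_{5n})$. By the maximum principle, the oscillation of $u$ outside $B_{j-1}$ is at most $O_j$. Let $u_0$ be a value of $u$ on $S_j$. Summing $(u-u_0)\Lc u=0$ over the complement of $B_{j-1}$ gives $\Ec_{5n}\leq O_j^2$. Hence $\Ec_{5n}\leq\frac C{C+1}\Ec_n$. Iterating from the scale $\max(\ell,n_*)$, we get for all $n\geq1$
\[
\osc_{\T_N\setminus B_n}u\leq C(\ell n_*/n)^\delta(1+R).
\]
This proves the first displayed bound. The second follows from $|u(y)|\leq N^{-2}\sum_z|u(y)-u(z)|$.

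Let $e=\{0,x'\}$ and $y,y'\notin B_n$. By the symmetry of $G$, $\kappa_e|u(y)-u(y')|$ is the current through $e$ for the potential $w=G(y,\cdot)-G(y',\cdot)$. This current is at most $1$. If $|\Cc_0|\leq n/4$, Lemma~\ref{lem:flux} bounds it by $\kappa_*\sum_{e'\in\partial\Cc_0}|\nabla w(e')|$. By symmetry again, each $|\nabla w(e')|$ is controlled, uniformly in $y,y'$, by the first bound for the edge $e'$ at the scale $n/2$. The last claim follows since $|\Cc_0|$ has exponential tails.
\end{proof}

\begin{lemma}\label{lem:conc}
For $x\neq y$ we have $G(x,y)-\E G(x,y)\prec|x-y|^{-\delta}$.
\end{lemma}

\begin{proof}
Put $\varepsilon_x(e)=\kappa_e|\nabla G(x,e)|^2$, so that $|\partial_eG(x,y)|^2=\varepsilon_x(e)\varepsilon_y(e)$. By Lemma~\ref{lem:dipole}, $\varepsilon_y(e)\prec(1+{\rm dist}(y,e))^{-2\delta}$. Testing the equation for $G(x,\cdot)$ against $(G(x,\cdot)-\min_{B_n(x)}G(x,\cdot))_+$ gives
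\[
\sum_{e\subset B_n(x)}\varepsilon_x(e)\leq G(x,x)-\min_{B_n(x)}G(x,\cdot)\leq\max_{z\in B_n(x)}R(x,z)\prec n^{\delta/2}.
\]
Consider the edges that are at least as close to $x$ as to $y$ and whose distance to $y$ is of order $n=2^i|x-y|$. They lie in $B_{Cn}(x)$, and the maximum of $(1+|\omega_e|^2)\varepsilon_y(e)$ over them is $\prec n^{-3\delta/2}$. Their contribution to the sum in \eqref{eq:poincare} is thus $\prec n^{-\delta}$. Sum over $i\geq0$ and exchange $x$ and $y$.
\end{proof}

For non-zero $k\in(2\pi/N)\Z^2\cap(-\pi,\pi]^2$ let $\widehat G_0(k)=\sum_y\E G(0,y)e^{ik\cdot y}$. Put $\xi_j(k)=e^{ik_j}-1$ and $\sigma(k)=|\xi(k)|^2\widehat G_0(k)$. Define $g_N=\sigma(2\pi\be_1/N)/(2\pi)$.

\begin{lemma}\label{lem:symbol}
We have $c\leq2\pi g_N\leq\E\rho_e$ and $|\sigma(k)-2\pi g_N|\leq C|k|^\delta$.
\end{lemma}

\begin{proof}
For $0\leq\mu\leq1$ let $u$ solve $(\Lc+\mu)u(x)=e^{ik\cdot x}$, with sum zero if $\mu=0$. The field $e^{-ik\cdot x}u(x)$ is stationary jointly with $\kappa$. Let $\widehat G_\mu(k)$ be its mean, and let $J_j(x)=\kappa_{x,x+\be_j}(u(x+\be_j)-u(x))$. Thomson's principle, with the flow $|\xi|^{-2}\nabla e^{ik\cdot x}$, gives
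\[
\E[\kappa_e|\nabla u(e)|^2]\leq\widehat G_\mu(k)\leq\widehat G_0(k)\leq\E\rho_e/|\xi(k)|^2 .
\]
By the maximum principle $|u|\leq1/\mu$ and $|\Lc u|\leq2$. Lemma~\ref{lem:flux} and H\"older's inequality then give
\begin{equation}\label{eq:J}
\|J_j(0)\|_{3/2}\leq C(1+\widehat G_0(k)^{1/2})\leq C/|k|,\qquad\kappa_e|\nabla u(e)|^2\prec\mu^{-2}.
\end{equation}
With $\widehat J_j(k)=\E J_j(0)$, the expectation of the equation reads
\begin{equation}\label{eq:div}
\sum_j\overline{\xi_j(k)}\,\widehat J_j(k)=1-\mu\widehat G_\mu(k).
\end{equation}
For $\mu=0$ and $k=2\pi\be_1/N$, \eqref{eq:J} and \eqref{eq:div} give the lower bound on $g_N$.

\emph{Fluctuations of $u$.} Let $\mu>0$ and $e=\{x,x'\}$. Put $w=G(x,\cdot)-G(x',\cdot)$ and $w_\mu=(\Lc+\mu)^{-1}(\delta_x-\delta_{x'})$, and let $\Xi_e=\kappa_e\sum_zw_\mu(z)^2$. The function $w_\mu$ minimises $\Ec(f-w)+\mu\sum_zf(z)^2$ over $f$. Let $\bar w$ be $w$ truncated at its minimum and maximum over $\T_N\setminus B_n(x)$, with $\bar w=0$ if that set is empty. Then $\Ec(\bar w)\leq\Ec(w,\bar w)\leq\osc\bar w$. The choice $f=w-\bar w$ and $n=\mu^{-1/4}$ gives, by Lemma~\ref{lem:dipole},
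\[
\mu\,\Xi_e\leq\kappa_e\osc\bar w+\mu(2n+1)^2\kappa_eR(x,x')^2\prec\mu^{\delta/4}.
\]
We have $|\partial_eu(0)|=\kappa_e|\nabla u(e)||w_\mu(0)|$. So \eqref{eq:poincare} and stationarity yield
\[
\Var u(0)\leq C\sum_{e\ni0}\E\big[(1+|\omega_e|^2)\,\Xi_e\,\kappa_e|\nabla u(e)|^2\big].
\]
Put $\epsilon=\delta/16$. The event $\{(1+|\omega_e|^2)\Xi_e>\mu^{-1+2\epsilon}\}$ has probability smaller than any power of $\mu$. By \eqref{eq:J} it contributes $O(1)$. Hence
\begin{equation}\label{eq:varu}
\Var u(0)\leq C|k|^{-2}\mu^{-1+2\epsilon}.
\end{equation}

Let $t\in(0,1]$ be a multiple of $2\pi/N$, let $t\leq|k|\leq2t$, and take $\mu=t^{2+\epsilon}$. We have $-\partial_\mu\widehat G_\mu=\E|u(0)|^2=\widehat G_\mu^2+\Var u(0)$. Integrating and using \eqref{eq:varu}, we get
\begin{equation}\label{eq:mass}
0\leq\widehat G_0(k)-\widehat G_\mu(k)\leq Ct^{-2+\epsilon}.
\end{equation}
Moreover $\tilde u=u-\E u$ satisfies $\|\tilde u(0)\|_3^3\leq2\mu^{-1}\Var u(0)\leq Ct^{-6+2\epsilon}$.

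\emph{Comparison of two frequencies.} Let $u'$ and $J'$ correspond to a second frequency $k'$ with $t\leq|k'|\leq2t$. The quantity
\[
\sum_j\E\big[(u(\be_j)-u(0))J'_j(0)\big]=\widehat G_\mu(k)\sum_j\xi_j(k)\widehat J_j(k')+\sum_j\E\big[(\tilde u(\be_j)-\tilde u(0))J_j'(0)\big]
\]
is symmetric in $k$ and $k'$. By stationarity, $\E[\tilde u(\be_j)J_j'(0)]=e^{i(k_j+k_j')}\E[\tilde u(0)J'_j(-\be_j)]$. The last sum therefore equals
\[
\E[\tilde u(0)\Lc u'(0)]+O\big(t\,\|\tilde u(0)\|_3\|J'(0)\|_{3/2}\big)=O(t^{-2+2\epsilon/3}).
\]
Consequently
\begin{equation}\label{eq:curl}
\widehat G_\mu(k)\sum_j\xi_j(k)\widehat J_j(k')=\widehat G_\mu(k')\sum_j\xi_j(k')\widehat J_j(k)+O(t^{-2+2\epsilon/3}).
\end{equation}
Take $k'=t\be_l$. For $j\neq l$, the reflection $x_j\mapsto1-x_j$ shows that $\widehat J_j(k')=0$. Multiply \eqref{eq:curl} by $(e^{-it}-1)\overline{\xi_l(k)}$ and sum over $l=1,2$. Using \eqref{eq:div}, \eqref{eq:mass} and $\widehat G_\mu(t\be_1)=\widehat G_\mu(t\be_2)$, we obtain
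\[
\sigma(k)=\sigma(t\be_1)+O(t^{2\epsilon/3}).
\]
Summing over $t=2^i\cdot2\pi/N$ proves the lemma for $|k|\leq1$. For $|k|>1$ it holds because $\sigma$ is bounded.
\end{proof}

The law of $\kappa$ depends on $N$, so we must also compare different tori.

\begin{lemma}\label{lem:couple}
Let $N'\geq N$ and $1\leq n\leq\sqrt N/10$. The conductances $\kappa$ on $\T_N$ and $\kappa'$ on $\T_{N'}$ can be coupled so that
\[
\E\max_{e\subset B_n}|\log\kappa_e-\log\kappa_e'|\leq Cn^2N^{-1/8}.
\]
\end{lemma}

\begin{proof}
Let $l=\lfloor\sqrt N\rfloor$ and place $\lfloor N'/l\rfloor^2$ disjoint $l\times l$ squares $Q$ in $\T_{N'}$. At most $CN'^2/l$ edges lie in no square. Let $\mathbf P$ be the law \eqref{eq:omega} on $\T_{N'}$. Define $\mathbf Q$ in the same way, with $\Dc$ replaced by the product of the spanning tree polynomials $\Dc_Q$ of the squares. This law is again Gaussian times log-concave, and the proof of Lemma~\ref{lem:env}(ii) applies to it. The density $\ud\mathbf P/\ud\mathbf Q$ is proportional to $e^{-\Psi/2}$, where $\Psi=\log\Dc-\sum_Q\log\Dc_Q$.

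The derivative $\partial_e\log\Dc$ is the probability that $e$ belongs to the weighted spanning tree. So $|\partial_e\Psi|\leq1$, and $\partial_e\Psi\leq0$ inside the squares by Rayleigh's principle. Counting the edges of the trees gives $\sum_e\partial_e\Psi\geq0$. Hence $\sum_e|\partial_e\Psi|^2\leq\sum_e|\partial_e\Psi|\leq CN'^2/l$, and
\[
|\Psi(\kappa)-\Psi(1)|\leq CN'l^{-1/2}\Big(\sum_e(\log\kappa_e)^2\Big)^{1/2}.
\]
The relative entropies therefore satisfy
\[
{\rm Ent}(\mathbf P|\mathbf Q)+{\rm Ent}(\mathbf Q|\mathbf P)=\tfrac12(\E_{\mathbf Q}\Psi-\E_{\mathbf P}\Psi)\leq CN'^2l^{-1/2}.
\]
Talagrand's transport inequality for such laws \cite[Chapter 9]{BGL} provides a coupling with $\E|\omega-\omega'|^2\leq2\,{\rm Ent}(\mathbf P|\mathbf Q)$. Some square contributes at most $Cl^{3/2}$ to this expectation.

The marginal of $\mathbf Q$ on a square does not depend on $N'$, and the argument also applies with $N'=N$. By translation invariance, we can thus couple the two tori so that $\E\sum_{e\subset Q}|\omega_e-\omega'_e|^2\leq Cl^{3/2}$ for one square $Q$. Some translate of $B_n$ in $Q$ contributes at most $Cn^2l^{-1/2}$, and we may assume that it is $B_n$. The bound on $\nabla\psi$ and the Cauchy--Schwarz inequality finish the proof.
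\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Let $y\neq0$ and $\ell=|y|^{1/2}$. Take a smooth function $\zeta$ supported in the unit disc with $\zeta(0)=1$. The Fourier multiplier $\zeta(\ell k)$ is the convolution with a kernel of total mass $1$, bounded by $C\ell^{-2}(1+|z|/\ell)^{-10}$. By Lemma~\ref{lem:dipole}, this convolution changes $\E G(0,y)$ by $O(\ell^{-\delta}\log(2\ell))$. By Lemma~\ref{lem:symbol}, the result of the convolution is
\[
N^{-2}\sum_{k\neq0}\zeta(\ell k)\widehat G_0(k)e^{ik\cdot y}=2\pi g_NN^{-2}\sum_{k\neq0}\zeta(\ell k)|k|^{-2}e^{ik\cdot y}+O(\ell^{-\delta}).
\]
The main term is $g_N$ times a mollification of $\Gc$ at scale $\ell/N$, evaluated at $y/N$. It equals $g_N\Gc(y/N)+O(1/\ell)$. With Lemma~\ref{lem:conc}, and with $0\leq G(0,0)-G(0,\be_1)\leq R(0,\be_1)$, this proves (i) with $g_N$ in place of $g$.

Next we localise the resistances. For $\ell\geq10$ and $z,z'\in B_{3\ell}$ put
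\[
R_\ell(z,z')=\sup\big\{2(f(z)-f(z'))-\Ec(f):\ f=0\text{ outside }B_{\ell^2}\big\}\leq R(z,z').
\]
Let $w=G(z,\cdot)-G(z',\cdot)$, and let $\bar w$ be $w$ truncated at its extreme values outside $B_{\ell^2}$. For $f=w-\bar w$ we have $\Ec(f)\leq\Ec(w,f)=f(z)-f(z')=R(z,z')-\osc\bar w$. So Lemma~\ref{lem:dipole} gives
\begin{equation}\label{eq:wired}
R(z,z')-R_\ell(z,z')\prec\ell^{-\delta/2}.
\end{equation}
The function $\log R_\ell(z,z')$ depends only on $(\log\kappa_e)_{e\subset B_{\ell^2+1}}$ and is $1$-Lipschitz for the maximum norm. We will use the identity
\begin{multline}\label{eq:polar}
G(z,z')-G(z,y')-G(y,z')+G(y,y')\\=\tfrac12\big[R(z,y')+R(y,z')-R(z,z')-R(y,y')\big].
\end{multline}

Take $(z,z',y',y)=(0,\ell\be_1,2\ell\be_1,3\ell\be_1)$ with $\ell=\lfloor N^{1/64}\rfloor$. On any torus $\T_{N'}$ with $N'\geq N$, the left side of \eqref{eq:polar} has expectation $2g_{N'}\log2+O(\ell^{-\delta})$. By \eqref{eq:wired}, Lemma~\ref{lem:couple} and $R_\ell\prec\log\ell$, the expectations of the right side on $\T_N$ and on $\T_{N'}$ differ by $O(N^{-c})$. Hence $g_N=g+O(N^{-c})$ for some $g$. This proves (i), and the bounds on $g$ follow from Lemma~\ref{lem:symbol}.

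For (ii) take $z,z'\in B$, $y=\ell\be_1$ and $y'=-\ell\be_1$, with $\ell$ large and fixed. By (i),
\[
G(z,y')+G(y,z')-G(y,y')-gL-g\big(c_0+\log(2/\ell)\big)\prec\ell^{-\delta}+\ell/N .
\]
With \eqref{eq:wired} and \eqref{eq:polar} this shows that $\Sigma_0-\Sigma^{(\ell)}\prec\ell^{-\delta/2}$ for large $N$. Here $\Sigma^{(\ell)}$ is a continuous function of finitely many conductances, and this function does not depend on $N$. By Lemma~\ref{lem:couple} the law of these conductances converges, so the law of $\Sigma_0$ converges too. By tightness, $F(\Sigma_0)$ can be approximated in $L^1$, uniformly in large $N$, by a smooth compactly supported function of finitely many $\log\kappa_e$. By \eqref{eq:poincare}, weighted spatial averages of such a function have variance $O(N^{-2})$. This proves (ii).
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Put $\alpha=r/2$, $\beta=1-\alpha$ and
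\[
a(u)=\alpha\log\sin(\alpha\pi u)+\beta\log\sin(\beta\pi u)-\log\sin(\pi u),\qquad0<u<1 .
\]
Kanter's representation \cite{Kan} states that $2e^{a(U)/\alpha}E^{-\beta/\alpha}$ has law $p$ when $U$ is uniform on $(0,1)$ and $E$ is an independent standard exponential variable. With $\Phi$ the standard normal distribution function, we may therefore take
\[
\psi(\omega)=\log2+\frac1\alpha\,a\big(1-e^{-(\omega_1^2+\omega_2^2)/2}\big)-\frac\beta\alpha\log\big(-\log\Phi(\omega_3)\big).
\]

The function $\Phi(z)/\Phi'(z)=\int_0^\infty e^{zt-t^2/2}\ud t$ is log-convex. So $\Phi'/\Phi$ is log-concave, and so is its tail integral $-\log\Phi$. Thus the last term of $\psi$ is convex. It is increasing, and its derivative is $O(z)$ as $z\to+\infty$.

For the middle term it suffices to show that $(1-u)a'(u)$ increases from $0$ to $1$. Then $y\mapsto a(1-e^{-y})$ is convex, increasing and $1$-Lipschitz. The two limits are immediate. The product formula for the sine gives, with $\zeta$ the Riemann zeta function,
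\[
\big((1-u)a'(u)\big)'=2\sum_{k\geq1}\zeta(2k)\,c_k(\alpha)\,u^{2k-2}\big(2k(1-u)-1\big),\quad c_k(\alpha)=1-\alpha^{2k+1}-\beta^{2k+1}.
\]
For $\alpha=1/2$ this sum is nonnegative, since then $(1-u)a'(u)=y\cot y$ with $y=\pi(1-u)/2$. The factor $2k(1-u)-1$ increases in $k$. So the sum is nonnegative for every $\alpha$, provided that $c_k(\alpha)/c_k(1/2)$ is nondecreasing in $k\geq1$. Now $c_0=0$ and
\[
\frac{c_{k+1}(\alpha)-c_k(\alpha)}{c_{k+1}(1/2)-c_k(1/2)}=\frac43\alpha\beta\big[(1+\alpha)(2\alpha)^{2k}+(1+\beta)(2\beta)^{2k}\big].
\]
The bracket is convex in $k$. It equals $3$ at $k=0$ and is at least $3$ at $k=1$, by Jensen's inequality. So the ratios of the increments are nondecreasing, and hence so are the ratios of their partial sums.

Finally, $a$ is bounded below, so $e^{-q\psi}\leq CE$ for $q=\alpha/\beta$. This gives the moment bound.
\end{proof}

\begin{lemma}\label{lem:regular}
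If $C_0$ is large enough, then for every $s$ the probability that $n\in[2,N/20]$ is not regular is at most $C_sn^{-s}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:env}(ii), we may treat the resistances and the clusters separately and assume in each case that the edges are independent. The sum of the resistances is handled by Rosenthal's inequality. Put $k=\lceil n^{1/10}\rceil$. With probability at least $1-Cn^2e^{-ck}$, all clusters meeting $B_{4n}$ have size at most $k$. The variables $\min(|\Cc_z|,k)^3$ have bounded means, are at most $k^3$, and split into $O(k^2)$ families of independent variables. Hoeffding's inequality for each family completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E.~A\"{\i}d\'ekon, \emph{Convergence in law of the minimum of a branching random walk}, Ann. Probab. \textbf{41} (2013), 1362--1426.

\bibitem{AW} S.~Armstrong and W.~Wu, \emph{The scaling limit of the continuous solid-on-solid model}, arXiv:2310.13630.

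\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BHM} J.~Barral, Y.~Hu, and T.~Madaule, \emph{The minimum of a branching random walk outside the boundary case}, Bernoulli \textbf{24} (2018), 801--841.

\bibitem{BW} D.~Belius and W.~Wu, \emph{Maximum of the Ginzburg--Landau fields}, Ann. Probab. \textbf{48} (2020), arXiv:1610.04195.

\bibitem{Ber} N.~Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. \textbf{22} (2017), paper 27.

\bibitem{BHR} A.~Bhattacharya, R.~S. Hazra, and P.~Roy, \emph{Point process convergence for branching random walks with regularly varying steps}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017), 802--818.

\bibitem{BK} M.~Biskup and R.~Koteck\'y, \emph{Phase coexistence of gradient Gibbs states}, Probab. Theory Related Fields \textbf{139} (2007), 1--39.

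\bibitem{BL} M.~Biskup and O.~Louidor, \emph{Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field}, Adv. Math. \textbf{330} (2018), 589--687.

\bibitem{BSpo} M.~Biskup and H.~Spohn, \emph{Scaling limit for a class of gradient fields with nonconvex potentials}, Ann. Probab. \textbf{39} (2011), 224--251.

\bibitem{BDZ} M.~Bramson, J.~Ding, and O.~Zeitouni, \emph{Convergence in law of the maximum of the two-dimensional discrete Gaussian free field}, Comm. Pure Appl. Math. \textbf{69} (2016), 62--123.

\bibitem{BS} D.~Brydges and T.~Spencer, \emph{Fluctuation estimates for sub-quadratic gradient field actions}, J. Math. Phys. \textbf{53} (2012), 095216.

\bibitem{BCS} S.~Buchholz, C.~Cotar, and F.~Schweiger, \emph{Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field}, arXiv:2608.14526.

\bibitem{Caf} L.~A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

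\bibitem{CH} X.~Chen and H.~Hou, \emph{Minimum and extremal process for a branching random walk outside the boundary case}, arXiv:2601.07129.

\bibitem{Dur} R.~Durrett, \emph{Maxima of branching random walks}, Z. Wahrsch. Verw. Gebiete \textbf{62} (1983), 165--170.

\bibitem{DG} P.~Dyszewski and N.~Gantert, \emph{The extremal point process for branching random walk with stretched exponential displacements}, arXiv:2212.06639.

\bibitem{DGH} P.~Dyszewski, N.~Gantert, and T.~H\"ofelsauer, \emph{The maximum of a branching random walk with stretched exponential tails}, arXiv:2004.03871.

\bibitem{Gan} N.~Gantert, \emph{The maximum of a branching random walk with semiexponential increments}, Ann. Probab. \textbf{28} (2000), 1219--1229.

\bibitem{GO} A.~Gloria and F.~Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. \textbf{39} (2011), 779--856.

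\bibitem{Kan} M.~Kanter, \emph{Stable densities under change of scale and total variation inequalities}, Ann. Probab. \textbf{3} (1975), 697--707.

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem{Mad} T.~Madaule, \emph{Convergence in law for the branching random walk seen from its tip}, J. Theoret. Probab. \textbf{30} (2017), 27--63.

\bibitem{RV} R.~Rhodes and V.~Vargas, \emph{Gaussian multiplicative chaos and applications: a review}, Probab. Surv. \textbf{11} (2014), 315--392.

\bibitem{SWZ} F.~Schweiger, W.~Wu, and O.~Zeitouni, \emph{Tightness of the maximum of Ginzburg--Landau fields}, arXiv:2403.11500.

\bibitem{SZ} F.~Schweiger and O.~Zeitouni, \emph{The maximum of log-correlated Gaussian fields in random environment}, arXiv:2205.07210.

\bibitem{Ye} Z.~Ye, \emph{Models of gradient type with sub-quadratic actions}, J. Math. Phys. \textbf{60} (2019).

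\end{thebibliography}

\end{document}
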